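\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{claim}{Claim}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}

\title{Statisticians with Private Data:\\ A Limit Theorem for Global Games without Complementarities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Each player of a finite game estimates its payoffs from a private sample. I characterize what is rationalizable, up to an arbitrarily small tolerance, when the samples are large. If the parameter space is rich, the answer is a set of actions determined by finite systems of inequalities in the true payoffs. This set is the same for all regular statistical models and priors. The analysis also yields the vanishing-noise limit of global games with arbitrary finite action sets, any number of players, a state of any dimension, and no strategic complementarities. Public data has a sharp threshold: against $n$ private observations, it changes nothing below the order $\sqrt n$ and restores the complete-information prediction above it.
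\end{abstract}

\section{Introduction}

Players rarely begin by knowing the game they are playing. They estimate it, and an analyst would like to know which predictions are safe once the estimates are accurate. \citet{Liang} studies this question when everyone sees the same data. She shows that, if learning rules converge uniformly, every strictly rationalizable action of the true game is eventually rationalizable with probability near one.

Firms, banks and governments also hold data of their own. Each must then consider that a rival's estimate may be a little higher, that the rival thinks the same of him, and so on across the parameter space. This is the reasoning behind the global games of \citet{CvD}. Two obstacles have kept that theory from giving a general answer. Its limit is understood for $2\times2$ games and for games with strategic complementarities, but not for games in general. And even with complementarities, the limit depends on the distribution of the noise \citep{FMP}, about which the analyst knows little.

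This paper addresses both obstacles. The solution concept is interim correlated $\eps$-rationalizability, where the tolerance $\eps>0$ is fixed but arbitrarily small. There are three main results.

Theorem \ref{thm:global} identifies the limit of global games for all finite games. The state may have any dimension, and payoffs need not be monotone in actions or in the state. The limit exists at every state. It is the largest correspondence from states to actions that satisfies a best-reply condition together with a finite-dimensional condition at its boundary.

Theorem \ref{thm:stat} shows that when the noise is sampling error, the limit is universal. Call a set of actions \emph{contagious} if it spreads along a line of types with normally distributed noise, whatever is played in the region not yet reached. Every finite game $u$ turns out to have a smallest contagious set $G(u)$. If the parameter space is rich, rationalizable play converges to $G(u)$, where $u$ is the true game. The statistical model, the priors and the dimension of the parameter do not matter. With two players, neither does the ratio of the sample sizes. The set $G(u)$ is the risk-dominant equilibrium of a generic $2\times2$ coordination game, and a single equilibrium in almost every supermodular game. On an open set of $3\times3$ coordination games it contains every action.

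Theorem \ref{thm:public} connects this prediction to the one for public data. Suppose that there are $k$ public observations and of the order of $n$ private ones. If $k/\sqrt n\to0$, play converges to $G(u)$. If $k/\sqrt n\to\infty$, it converges to the whole rationalizable set of $u$.

In Theorems \ref{thm:global} and \ref{thm:stat} the tolerance is needed only to show that actions survive. The statements that actions are eliminated hold also for exact rationalizability, and hence for all Bayesian equilibria. Section \ref{sec:ext} shows that the tolerance can be replaced by slight ambiguity about beliefs, and says what remains open without either.

\subsection{Related Literature}

The closest results concern global games. \citet{FMP} prove limit uniqueness for supermodular games with a scalar state. \citet{BDH} show that this selection depends only on the realized game and the noise. Both papers use an auxiliary game on the line with a flat prior, and my definition of contagion adapts that device to games whose actions have no order. \citet{Oury} shows that a selection which is noise-independent in one dimension remains so in higher dimensions. \citet{HS} give $p$-dominance conditions for selection in monotone games. \citet{Veiel} ties failures of limit uniqueness in two-player supermodular games with multidimensional noise to better-response cycles; I rely on the account of that working paper in \citet{Golden}. Cycles also drive my examples, although for the statisticians studied here, uniqueness fails only on a null set of supermodular games. To my knowledge, no earlier work characterizes the limit for general finite games. Because I use a tolerance, my theorems do not formally contain the exact results just cited.

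\citet{CEMS} prove that private learning generates approximate common knowledge when parameters and signals are finite. A continuum of parameters is therefore essential here. The square-root comparison of public and private precision is due to \citet{Hellwig} and \citet{MS}, in coordination games with normal signals. Theorem \ref{thm:public} establishes it for all finite games and all regular models on finite alphabets. \citet{WY} show that suitable perturbations of higher-order beliefs can select any rationalizable action. Theorem \ref{thm:stat} says that the perturbations produced by regular independent sampling leave no such freedom.

Several tools come from the study of moving fronts. Direction-dependent spreading in monotone recursions goes back to \citet{Weinberger}; see also \citet{IPS}. Lemma \ref{lem:upper} uses the test-function method of \citet{BS}. Describing a largest invariant set by its nearest-point normals is familiar from differential games \citep{Cardaliaguet}. The new work lies mainly in the lower bounds, Lemmas \ref{lem:lower} and \ref{lem:local}. There, many unordered actions have interacting boundaries, and no background behavior is known in advance.

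\section{Examples}\label{sec:examples}

Both examples have two players, and every entry of the payoff matrix is unknown. Each entry equals $2\theta-1$, where $\theta\in(0,1)$ is the bias of a separate coin. Each player privately watches $n$ tosses of every coin and updates a prior with a continuous positive density.

Say that an action \emph{survives} if, for every small $\eps>0$, it is $\eps$-rationalizable with probability tending to one as $n\to\infty$. Say that it \emph{vanishes} if this probability tends to zero. In both games all actions are strictly rationalizable under complete information, so public data would eliminate nothing.

\subsection{Speculation}

Each of two traders either stays out, earning $0$, or takes a position $k\in\{1,2,3\}$. Under the true payoffs, position $k$ costs $c_k\in(0,1)$. It returns $1$ if the other trader holds position $k-1$ (modulo 3), and nothing otherwise. Let $\Phi$ be the standard normal distribution function.

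\begin{claim}\label{claim:spec}
If $\Phi^{-1}(c_1)+\Phi^{-1}(c_2)+\Phi^{-1}(c_3)>0$, all positions vanish. Otherwise all positions survive.
\end{claim}

For instance, with costs $(0.1,c,c)$, speculation ends when $c$ exceeds approximately $0.739$. The criterion involves normal quantiles although the data are coin tosses, and it would be the same for any other regular source of data.

\subsection{Coordination}

Two firms choose among three standards. A firm earns $1$ if they choose the same one. It earns $\gamma\in(0,1)$ if it chooses $k+1$ (modulo 3) when the other chooses $k$, and $0$ otherwise. There are three strict equilibria.

\begin{claim}\label{claim:coord}
Every action survives in this game, and in all games sufficiently close to it.
\end{claim}

Each standard can invade the previous one, so none of them drives out the others. A general theory of private learning must therefore be set-valued, even for generic coordination games.

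\section{Approach}

\subsection{Preliminaries}

\paragraph{Games.} The set $\I$ of players is finite, with $|\I|\ge2$. The action sets $A_i$ are finite and disjoint. Write $A=\prod_iA_i$ and $\A=\bigcup_iA_i$. A \emph{block} is a set $Q\subseteq\A$ such that every $Q_i:=Q\cap A_i$ is nonempty, and $Q_{-i}:=\prod_{j\ne i}Q_j$. A game is a point $u\in\R^{\I\times A}$, and $\|\cdot\|$ is the sup-norm on games.

The parameter space $\Theta\subseteq\R^d$ is open, with Euclidean norm $|\cdot|$. A bounded continuous map $g$ assigns a game to each parameter. The unknown parameter, regarded as a random variable, is written $\vartheta$.

\paragraph{Rationalizability.} A type space consists of standard Borel spaces $T_i$ and measurable beliefs $\pi_i:T_i\to\Delta(\Theta\times T_{-i})$. Let $R$ measurably assign to each type a nonempty set of his own actions, and put $R(t_{-i})=\prod_{j\neq i}R(t_j)$. The \emph{margin} of $a\in A_i$ at $t\in T_i$ is
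\[
M(a,t;R)=\min_{\alpha\in\Delta(A_i)}\int\max_{b\in R(t_{-i})}\big[g(\vartheta)_i(a,b)-g(\vartheta)_i(\alpha,b)\big]\,d\pi_i(t)\ \le\ 0 .
\]
By the minimax theorem, $M(a,t;R)\ge-\eps$ exactly when $a$ is an $\eps$-best reply to some conjecture supported on $R$ \citep[compare][Proposition 1]{CDFX}.

Start from all actions and repeatedly delete those with margin below $-\eps$. What remains is the set $S^\eps(t)$ of \emph{$\eps$-rationalizable} actions \citep{DFM06,DFM07}. It is nonempty and increasing in $\eps\ge0$. Monotonicity of $M$ in $R$ and dominated convergence give the usual fixed-point property:
\begin{equation}\label{eq:fix}
S^\eps\text{ is the largest $R$ such that $M(a,t;R)\ge-\eps$ whenever $a\in R(t)$.}
\end{equation}

\paragraph{Limits.} I consider sequences of type spaces $(T_i^n,\pi_i^n)_{i\in\I}$, with $\eps$-rationalizable sets $S_n^\eps$. A type $t$ carries an estimate $x(t)\in\Theta$, which is measurable in $t$ and may be undefined for some types.

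\begin{definition}\label{def:conv}
\emph{Play converges to the block $B$ at $\theta$} if there is $\bar\eps>0$ with the following property. For all $\eps\in(0,\bar\eps)$, all $i$, and all types $t^n\in T_i^n$ with $x(t^n)\to\theta$, we have $S_n^\eps(t^n)=B_i$ for all large $n$.
\end{definition}

\subsection{Two Sources of Beliefs}\label{sec:beliefs}

\paragraph{Global Games.} Let $\Theta=\R^d$ and let $g$ be uniformly continuous. Player $i$ observes $x_i=\vartheta+\sigma_ne_i$, where $\sigma_n\downarrow0$. This signal is both his type and his estimate. The noise $e=(e_i)_{i\in\I}$ is independent of $\vartheta$. It has an arbitrary joint density with $\mathbb E\exp(c|e|)<\infty$ for some $c>0$. Each player has his own prior, possibly improper, with a uniformly continuous log-density.

\paragraph{Statisticians.} A \emph{regular model} is a $C^2$ family $(P_\theta)_{\theta\in\Theta}$ of full-support distributions on a finite set, with two properties. The Fisher information $J(\theta)$ is everywhere nonsingular, and $P_{\theta^k}\to P_\theta$ implies $\theta^k\to\theta$.

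Player $i$ privately observes $n_i$ draws from a regular model $P^i$, where $n_i/n\to\lambda_i\in(0,\infty)$. All draws are independent given the parameter. With three or more players the model is the same for everyone; with two players it need not be. Each player updates his own proper prior, which has a continuous positive density on $\Theta$. Models, priors and sample sizes are common knowledge.

A type is a sample. If the sample has empirical distribution $q$, its estimate $x(t)$ is a maximizer $x$ of the likelihood with $\|q-P^i_x\|_1\le n^{-1/4}$. If there is no such maximizer, the estimate is undefined. Players condition on their whole samples, and the estimate serves only the analysis. Here $\sigma_n:=n^{-1/2}$.

\subsection{Contagious Blocks}

The limits will be described by an auxiliary problem in which the game $u$ is fixed and types lie on a line. Player $i$ believes that $j$'s position exceeds his own by $\zeta^i_j$. A \emph{scalar noise} $\zeta$ specifies, for each $i$, the law of the vector $(\zeta^i_j)_{j\neq i}$, whose coordinates are required to be atomless.

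A \emph{cutoff vector} is a point $\tau\in[-\infty,\infty]^{\A}$ that equals $+\infty$ on some block. It makes action $b$ available at all positions up to $\tau_b$. If $a\in A_i$ has a finite cutoff, its margin at that cutoff is
\[
m_a(\tau)=\min_{\alpha\in\Delta(A_i)}\mathbb E\Big[\max\big\{u_i(a,b)-u_i(\alpha,b)\ :\ b\in A_{-i},\ \tau_{b_j}\ge\tau_a+\zeta^i_j\ \ \forall j\ne i\big\}\Big]\le0 .
\]

\begin{definition}
Fix $u$ and $\zeta$, and let $Q\subseteq B$ be blocks.
\begin{itemize}
\item[(a)] $Q$ is \emph{contagious within $B$} if some $\tau$ that is $+\infty$ on $Q$, finite on $B\setminus Q$ and $-\infty$ elsewhere satisfies $m_a(\tau)<0$ for all $a\in B\setminus Q$. When $B=\A$, say that $Q$ is \emph{contagious}.
\item[(b)] A nonempty set $L\subseteq\A\setminus Q$ \emph{invades} $Q$ if some $\tau$ that is $+\infty$ on $Q$, finite on $L$ and $-\infty$ elsewhere satisfies $m_a(\tau)=0$ for all $a\in L$.
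\end{itemize}
\end{definition}

In (a), each action of $B\setminus Q$ is strictly dominated at its own cutoff, so these actions lose ground together. In (b), the actions in $L$ hold their ground with one another's help. Exactly one of the two occurs.

\begin{lemma}\label{lem:alt}
$Q$ is contagious within $B$ if and only if no subset of $B\setminus Q$ invades $Q$.
\end{lemma}

\section{Asymptotic Results}\label{sec:results}

\subsection{The Limit of a Global Game}

Each direction $\nu\in\R^d\setminus\{0\}$ defines a scalar noise $\zeta^i_j=\nu\cdot(e_j-e_i)$, the \emph{noise in direction $\nu$}. Let $E$ assign a block $E(\theta)$ to each parameter. For a block $Q$, let
\[
F_Q=\{\theta:E(\theta)\not\subseteq Q\}
\]
be the region in which some action outside $Q$ is used.

\begin{definition}\label{def:viable}
$E$ is \emph{viable} if it has a closed graph and satisfies two conditions.
\begin{itemize}
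\item[(V1)] Every $a\in E(\theta)_i$ is a best reply in $g(\theta)$ to some belief on $E(\theta)_{-i}$.
\item[(V2)] If $Q$ is a block and $\theta$ is a point of $F_Q$ nearest to some $y\ne\theta$, then $Q$ is not contagious within $Q\cup E(\theta)$, for the game $g(\theta)$ and the noise in direction $y-\theta$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:global}
Every global game has a largest viable correspondence $V$, and play converges to $V(\theta)$ at every $\theta\in\R^d$.
\end{theorem}

Viability mentions neither priors nor hierarchies of beliefs, and it involves the noise only through its one-dimensional projections. Whenever $V(\theta)$ is a single action profile, that profile is eventually the only exactly rationalizable one near $\theta$.

The reason for (V2) is that a boundary touched by a ball looks flat, or worse, to a player whose noise is small. If $Q$ were contagious there, the boundary would be pushed back. The converse is harder. Different actions have different boundaries, these can cross, and the order in which actions support one another changes at the crossings. The proof covers each region by balls whose radii are adjusted, action by action, at the scale of the noise. It handles the crossings by favoring balls that need less outside support, on a hierarchy of intermediate scales.

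\subsection{The Statisticians' Solution}

In general $V(\theta)$ depends on the noise and on the entire map $g$. For statisticians both dependences disappear, provided that the model allows any block to be subsidized. Let $v^Q$ be the game that pays a player $1$ if his own action is in $Q$, and $0$ otherwise. Let $\theta^*$ be the true parameter and $u=g(\theta^*)$.

\begin{assumption}[Richness]\label{ass:rich}
For each block $Q$ there is a continuous path $(\theta_s)_{s\ge0}$ in $\Theta$, with $\theta_0=\theta^*$, such that each $g(\theta_s)$ is a positive multiple of $u+sv^Q$.
\end{assumption}

This assumption plays the role of dominance regions. It holds at every parameter of the coin-tossing model of Section \ref{sec:examples}, for any number of players, along the path of games $(u+sv^Q)/(1+s)$.

Define the \emph{Gaussian noise} by $\zeta^i_j=W_j/\sqrt{\lambda_j}-W_i/\sqrt{\lambda_i}$, where the $W_j$ are independent standard normals. Rescaling a scalar noise does not affect contagion, so with two players we may take $\zeta^i_j$ to be standard normal.

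\begin{theorem}\label{thm:stat}
\begin{itemize}
\item[(a)] Every finite game $u$ has a smallest contagious block $G(u)$ for the Gaussian noise.
\item[(b)] If the players are statisticians and Assumption \ref{ass:rich} holds, play converges to $G(u)$ at $\theta^*$. In particular, for every small $\eps>0$,
\[
\Pr\nolimits_{\theta^*}\big(S^\eps_n(t_i)=G(u)_i\text{ for all }i\big)\to1 .
\]
\end{itemize}
\end{theorem}

The analyst thus needs to know only the true payoffs and, with three or more players, the relative sample sizes. Asymptotic normality is used in two ways. It removes the details of the model, and it makes the noise the same in every direction up to scale. A block that is contagious in one direction is then contagious in all of them, and it spreads along any path, however curved.

The proof that all of $G(u)$ survives is local. Any rationalizable action can be spread over a large neighborhood of estimates at a small loss in margin. This creates a common background of actions, and by Lemma \ref{lem:alt} new actions invade it until it is contagious. Comparing the two bounds also proves part (a).

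\begin{proposition}\label{prop:G}
\begin{itemize}
\item[(a)] $G(u)_i$ is exactly the set of best replies to beliefs on $G(u)_{-i}$.
\item[(b)] Let $p_i\ge0$ and $\sum_ip_i\le1$. Suppose that, for each $i$, the block $Q$ contains all best replies of $i$ to beliefs that give $Q_{-i}$ probability at least $p_i$. Then $G(u)\subseteq Q$.
\item[(c)] Label each $A_i$ by consecutive integers, and suppose that $u$ has increasing differences. Put $u^s_i(a)=u_i(a)+sa_i$. Then $G(u^s)$ is a single action profile for all but finitely many $s\in\R$. Hence $G$ is a single profile in almost every supermodular game.
\end{itemize}
\end{proposition}

By (a), $G(u)$ is a tight curb set in the sense of \citet{BW}, with correlated beliefs allowed. It therefore contains the support of a Nash equilibrium, and it is a strict equilibrium when it is a single profile. Part (b) is the counterpart of the $p$-dominance criteria of \citet{KM}, \citet{FMP} and \citet{Tercieux}, and it gives risk dominance in $2\times2$ games. Part (c) gives generic limit uniqueness under complementarities with a parameter of any dimension. Only the true game has to be supermodular.

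\section{Public Data}\label{sec:public}

Now let the statisticians also share $k_n$ public draws from a regular model $P^0$, independent of the private draws given the parameter. Let $\mathrm{Rat}(u)$ be the block that survives iterated deletion of strictly dominated actions in $u$. Call an action \emph{strictly rationalizable} if it lies in a block $B$ such that every $a\in B_i$ is the unique best reply to some belief on $B_{-i}$.

\begin{theorem}\label{thm:public}
For every small $\eps>0$, the following hold with probability tending to one under $\theta^*$.
\begin{itemize}
\item[(a)] If $k_n/\sqrt n\to0$ and Assumption \ref{ass:rich} holds, then $S^\eps_n(t_i)=G(u)_i$ for all $i$.
\item[(b)] If $k_n/\sqrt n\to\infty$, then $S^\eps_n(t_i)=\mathrm{Rat}(u)_i$ for all $i$. Moreover, $S^0_n(t_i)$ contains all of $i$'s strictly rationalizable actions.
\end{itemize}
\end{theorem}

Thus the public-data prediction needs only a vanishing fraction of the data to be public. On the other hand, a public sample of size $n^{1/3}$ estimates the parameter consistently and still has no effect on limiting play.

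The threshold arises as follows. Consider a type whose private estimate is a fixed distance from the public one. Over one private standard error, his public log-likelihood changes by an amount of order $k_n/\sqrt n$. If this is large, he is nearly sure that the others' estimates are closer to the public estimate than his own, and contagion stops with him. If it is small, the public sample tells him almost nothing about where he stands relative to the others.

\section{Extensions}\label{sec:ext}

\paragraph{Exact Optimization with Plausible Beliefs.} \citet{Liang} keeps best replies exact and allows a set of plausible beliefs, following \citet{BSi}. Theorem \ref{thm:stat} has a version of this kind. Let type $t$ hold any belief $(1-\eta)\pi_i(t)+\eta\pi'$, with $\pi'$ arbitrary. Repeatedly delete the actions that are not exact best replies to any such belief and any conjecture on the remaining actions. Call the result $\tilde S^\eta$.

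Under Assumption \ref{ass:rich}, there is $c>0$ such that every action is dominant by a margin $c$ at some parameter. Concentrating $\pi'$ on that parameter turns a $c\eta$-best reply into an exact one. Conversely, if payoff differences are at most $C$, an exact best reply to a plausible belief is a $C\eta/(1-\eta)$-best reply under $\pi_i(t)$. So
\[
S^{c\eta}\subseteq\tilde S^\eta\subseteq S^{C\eta/(1-\eta)} .
\]
For small $\eta$, the probability that $a\in\tilde S^\eta_n(t_i)$ therefore tends to one if $a\in G(u)_i$ and to zero otherwise. This probability is the private-data analogue of the upper endpoint of Liang's confidence set. By a diagonal argument, $\eta$ or $\eps$ may also tend to zero sufficiently slowly with $n$.

\paragraph{Other Statistical Models.} Finite alphabets enter Theorem \ref{thm:stat} only through Lemma \ref{lem:bvm}, which states locally uniform asymptotic normality of the estimate and of the posterior. The theorem holds for any model with those two properties.

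\paragraph{What Remains Open.} With zero tolerance and no ambiguity, Theorem \ref{thm:stat} shows that all actions outside $G(u)$ are eliminated. This settles exact rationalizability when $G(u)$ is a single profile. I have not proved that every action of a larger $G(u)$ is exactly rationalizable, even for generic $u$. I have also not treated the boundary case in which $k_n$ is of order $\sqrt n$.

\section{Conclusion}

Private learning about a continuous parameter does not lead players back to the complete-information game. In every finite game, under regular independent sampling and rich payoff uncertainty, it leads to the smallest contagious block. This prediction does not require the analyst to choose a noise distribution, because the central limit theorem supplies one. Whether it or the complete-information prediction applies depends on the number of public observations relative to the square root of the number of private ones.

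\appendix
\bigskip
\begin{center}{\Large Appendix}\end{center}

\section{Proofs for Section \ref{sec:examples}}

The coin-tossing model is regular and rich. By Theorem \ref{thm:stat}, it is enough to examine $G(u)$ with standard normal $\zeta$.

\subsection{Proof of Claim \ref{claim:spec}}

Let $Q$ be the block in which both traders stay out, and give position $k$ the cutoff $\tau_k$ for both traders. If the sum in the claim is positive, we can arrange $\tau_{k-1}-\tau_k<\Phi^{-1}(c_k)$ for all $k$. Comparison with staying out gives $m_k(\tau)\le\Phi(\tau_{k-1}-\tau_k)-c_k<0$. So $G(u)=Q$.

Otherwise we can arrange $\tau_{k-1}-\tau_k\ge\Phi^{-1}(c_k)$ for all $k$. At its cutoff, position $k$ is then a best reply to the conjecture that the opponent plays $k-1$ where it is available and stays out elsewhere. The positions invade $Q$, so $G(u)$ contains one of them. By Proposition \ref{prop:G}(a), it contains the whole best-reply cycle, which passes through all three positions of both traders. \qed

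\subsection{Proof of Claim \ref{claim:coord}}

By Proposition \ref{prop:G}(a), $G(u)$ contains the same standards for both firms. If one is missing, some $k$ is included while $k+1$ is not. Give $k+1$ the cutoff $0$ for both firms. Against an even mixture of $k$ and $k+1$, the standards $k$, $k+1$, $k+2$ earn $1/2$, $(1+\gamma)/2$, $\gamma/2$. So $k+1$ invades $G(u)$, contrary to Lemma \ref{lem:alt}. All the best replies used are strict, so the argument applies to nearby games. \qed

\section{Proofs for the Main Results}

Rescale $g$ so that all its payoff differences lie in $[-1,1]$. Sequences of types may be indexed by a subsequence of $n$. I often write $\sigma$ for $\sigma_n$.

\subsection{Preliminary Lemmas}

The margin $m_a(\tau)$ is nondecreasing in $\tau_b$ for $b\neq a$, and it is unchanged when a constant is added to $\tau$. It changes by at most $2\|u-u'\|$ when $u$ is replaced by $u'$. On cutoff vectors with $\tau_a$ finite and $\tau=+\infty$ on a given block, it is jointly continuous in $(\tau,u)$, by dominated convergence and the absence of atoms. If $\zeta^i_j=\nu\cdot\xi_j$ and $\xi$ has a density, the same argument gives joint continuity in $(\tau,u,\nu)$ for $\nu\ne0$.

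\begin{proof}[Proof of Lemma \ref{lem:alt}]
Suppose that $\tau$ certifies contagion and $\tau'$ certifies that $L\subseteq B\setminus Q$ invades. Let $a\in L$ maximize $\tau'_a-\tau_a$, and translate $\tau'$ so that this maximum is zero. Then $\tau'\le\tau$ and $\tau'_a=\tau_a$, so $0=m_a(\tau')\le m_a(\tau)<0$, a contradiction.

Conversely, suppose that $B\ne Q$ and no subset of $B\setminus Q$ invades. For $w\in\Delta(B\setminus Q)$, let $\tau(w)$ equal $\log w$ on $B\setminus Q$, $+\infty$ on $Q$, and $-\infty$ elsewhere. Put $f_a(w)=-w_am_a(\tau(w))$, with $f_a(w)=0$ if $w_a=0$. These functions are continuous. The support of $w$ does not invade, so $\max_af_a(w)>0$ for every $w$. By compactness this maximum is at least some $c>0$.

Every $w$ thus belongs to one of the closed sets $\{f_a\ge c\}$ with $a$ in the support of $w$. By the Knaster--Kuratowski--Mazurkiewicz lemma these sets have a common point $w$. It has full support, and $\tau(w)$ certifies contagion.
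\end{proof}

From the viewpoint of $t\in T^n_i$, let $\xi_j=(x(t_j)-x(t))/\sigma_n$, with $\xi_j=\infty$ if $x(t_j)$ is undefined. Both environments will be shown to satisfy the following condition.

\begin{itemize}
\item[(L)] For each $i$ and $\theta\in\Theta$, there are types $t^n\in T_i^n$ with $x(t^n)\to\theta$ as $n\to\infty$. Along any such sequence, beliefs about $\vartheta$ converge weakly to the point mass at $\theta$. Beliefs about $(\xi_j)_{j\ne i}$ converge weakly to a probability $\Lambda_i^\theta$ on $(\R^d)^{\I\setminus\{i\}}$, which depends only on $(i,\theta)$ and has a density.
\end{itemize}

Under (L), the noise at $\theta$ in direction $\nu$ is given by the laws of $(\nu\cdot\xi_j)_{j\ne i}$ under the $\Lambda^\theta_i$. Viability is defined with this noise.

\begin{lemma}\label{lem:margin}
Let $t^n\in T^n_i$ have beliefs about $g(\vartheta)$ that converge weakly to the point mass at $u$, and beliefs about $\xi$ that converge weakly to a law $\Lambda$ with a density. Fix $\nu\neq0$, $a\in A_i$, and a cutoff vector with $\tau_a$ finite. Compute $m_a$ from $u$ and the law of $(\nu\cdot\xi_j)_j$ under $\Lambda$. Put $A_j(s)=\{b\in A_j:\tau_b\ge\tau_a+s\}$.
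\begin{itemize}
\item[(a)] Suppose that for each $\eta>0$, $R^n(t_j)\subseteq A_j(\nu\cdot\xi_j-\eta)$ for all $j\ne i$ with $t^n$-probability tending to one. Then $\limsup M(a,t^n;R^n)\le m_a(\tau)$.
\item[(b)] Suppose that for each $\eta>0$, $R^n(t_j)\supseteq A_j(\nu\cdot\xi_j+\eta)$ for all $j\ne i$ with $t^n$-probability tending to one. Then $\liminf M(a,t^n;R^n)\ge m_a(\tau)$.
\end{itemize}
\end{lemma}

\begin{proof}
Replace $g(\vartheta)$ by $u$ and $R^n(t_j)$ by $A_j(\nu\cdot\xi_j\mp\eta)$. Up to $o(1)$, this raises the margin in (a) and lowers it in (b). The new integrand is bounded, $\Lambda$-a.e.\ continuous in $\xi$, and uniformly Lipschitz in $\alpha$. So the new margin converges to $m_a$ evaluated with $\tau_a\mp\eta$ in place of $\tau_a$. Let $\eta\to0$.
\end{proof}

Let $E^*(\theta)$ consist of the actions $a$ for which there are a subsequence, tolerances $\eps_n\to0$, and types $t^n$ with $x(t^n)\to\theta$ and $a\in S^{\eps_n}_n(t^n)$. Under (L) this is a block. A diagonal argument shows that $E^*$ has a closed graph. Since $\A$ is finite, each $\theta$ has a closed ball $N\subseteq\Theta$ around it and an $\bar\eps>0$ such that
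\begin{equation}\label{eq:usc}
S^\eps_n(t)\subseteq E^*(\theta)\quad\text{for all large $n$, all $\eps\le\bar\eps$, and all $t$ with $x(t)\in N$.}
\end{equation}

\begin{lemma}\label{lem:upper}
Under (L), $E^*$ is viable.
\end{lemma}

\begin{proof}
Let $a\in E^*(\theta)_i$ and take a sequence as in the definition of $E^*$. Pass to the limit in $M(a,t^n;S_n^{\eps_n})\ge-\eps_n$, using (L) and (\ref{eq:usc}). This shows that no mixture strictly dominates $a$ on $E^*(\theta)_{-i}$ in $g(\theta)$. The minimax theorem gives (V1).

Suppose that (V2) fails at $Q,\theta,y$, with contagion certified by $\tau$. Let $\nu=y-\theta$ and $\varphi(x)=-|x-(y+\theta)/2|^2$. Then $\theta$ is the unique maximizer of $\varphi$ on $F_Q$, and $\nabla\varphi(\theta)=\nu$. Take a subsequence and tolerances $\eps_n$ witnessing that some action outside $Q$ belongs to $E^*(\theta)$.

Consider all pairs $(t,a)$, for any player, with $x(t)\in N$ and $a\in S^{\eps_n}_n(t)\setminus Q$. For large $n$ such pairs exist, and $\tau_a$ is finite for them by (\ref{eq:usc}). Choose $(t^n,a^n)$ within $\sigma^2$ of the supremum of
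\[
\varphi(x(t))-\sigma\tau_a .
\]
Along a further subsequence, $a^n=a$ and $x(t^n)\to\theta'$. Then $\theta'\in F_Q$, and comparison with the witnessing types gives $\varphi(\theta')\ge\varphi(\theta)$. Hence $\theta'=\theta$.

If $x(t_j)\in N$ and $b\in S_n^{\eps_n}(t_j)\setminus Q$, near-maximality gives
\[
\tau_b-\tau_a\ \ge\ \frac{\varphi(x(t_j))-\varphi(x(t^n))}{\sigma}-\sigma\ =\ \nabla\varphi(x(t^n))\cdot\xi_j-\sigma|\xi_j|^2-\sigma .
\]
Lemma \ref{lem:margin}(a) yields $\limsup M(a,t^n;S_n^{\eps_n})\le m_a(\tau)<0$. This contradicts (\ref{eq:fix}).
\end{proof}

\subsection{Proof of Theorem \ref{thm:global}}

Let $p_i$ be player $i$'s prior density. Given $x_i=x$, his posterior on $e$ reweights the law of $e$ in proportion to $p_i(x-\sigma e_i)/p_i(x)$. By uniform continuity of $\log p_i$, this ratio tends to one uniformly in $x$, and it is at most $\exp(C(1+\sigma|e_i|))$ for a constant $C$. By dominated convergence, the posterior converges in total variation to the law of $e$, uniformly in $x$.

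So (L) holds, with $\Lambda_i$ the law of $(e_j-e_i)_{j\neq i}$. Moreover, along \emph{any} sequence of signals $x^n$, bounded or not, beliefs about $\xi$ converge to $\Lambda_i$ and $\|g(\vartheta)-g(x^n)\|\to0$ in probability.

\begin{lemma}\label{lem:lower}
Let $E$ be viable in a global game, and let $\eps>0$. There is $r>0$ such that, for all large $n$, $E(\theta)_i\subseteq S^\eps_n(x_i)$ whenever $|x_i-\theta|<r$.
\end{lemma}

The theorem follows from this lemma. Together with (\ref{eq:usc}), it shows that every viable $E$ is contained in $E^*$, so $V=E^*$ by Lemma \ref{lem:upper}. Applied to $E^*$, it gives the inclusion opposite to (\ref{eq:usc}).

\begin{proof}[Proof of Lemma \ref{lem:lower}]
Choose $r$ so that $|\theta-\theta'|\le2r$ implies $\|g(\theta)-g(\theta')\|\le\eps/4$. Let $E_a=\{\theta:a\in E(\theta)\}$, a closed set, and ignore the actions for which it is empty. Let $d_a$ be the distance to $E_a$, and let $K=|\A|$.

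\medskip\noindent\emph{Step 1: Layers.} Let $D$ be the set of points $y$ with two properties: every $d_a^2$ is differentiable at $y$, and $d_a(y)=d_b(y)$ implies $d_a=d_b$ near $y$. The first holds almost everywhere, by Rademacher's theorem. The second holds off the boundaries of finitely many closed sets, hence on a dense open set. So $D$ is dense.

For $y\in D$, the nearest point of $E_a$ is unique and equals $\theta_a(y):=y-\frac12\nabla d_a^2(y)$. Consequently, actions at the same distance from $y$ have the same nearest point.

Fix $y\in D$. I arrange the actions in ordered layers, with $E(y)$ as layer $0$. Go through the positive values $\delta$ of $d_a(y)$ in increasing order, and let $\theta$ be the common nearest point at distance $\delta$. Put $B=\{a:d_a(y)\le\delta\}$, and begin with the block $Q=\{a:d_a(y)<\delta\}$.

As long as $Q\ne B$, the point $\theta$ is nearest to $y$ in $F_Q$, and $Q\cup E(\theta)=B$. By (V2) and Lemma \ref{lem:alt}, some $L\subseteq B\setminus Q$ invades $Q$, for the game $g(\theta)$ and the direction $y-\theta$. Make $L$ the next layer, record its cutoffs $(\tau_a(y))_{a\in L}$, replace $Q$ by $Q\cup L$, and repeat. Let $k_a(y)\le K$ be the index of the layer containing $a$.

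Within each layer, define $\tau^n_a(y)$ by reducing to $\sigma^{-1/2}$ every larger gap between consecutive cutoffs, and then translating so that the least cutoff is $0$. In layer $0$ put $\tau_a^n(y)=0$. Thus $0\le\tau_a^n(y)\le K\sigma^{-1/2}$.

\medskip\noindent\emph{Step 2: The candidate.} For $0\le k\le K$ let $\beta_k=\sigma^{3^{k-K-1}}$. These numbers tend to zero, and for large $n$ they decrease in $k$. They satisfy
\[
\sqrt{\beta_k}=o(\beta_{k-1}),\qquad \sigma^{1/2}=o(\beta_K).
\]
For $y\in D$ and $x\in\R^d$ define
\[
\psi_{a,y}(x)=|x-\theta_a(y)|^2+|x-y|^2-\beta_{k_a(y)}-2\sigma\tau^n_a(y),\qquad w_a(x)=\inf_{y\in D}\psi_{a,y}(x).
\]
Let $R^n$ give the type $x$ of player $i$ the actions $a\in A_i$ with $w_a(x)<r^2$. Each action is given to an open set of types. Letting $y\to x$ shows that $w_a\le d_a^2$. Hence
\begin{equation}\label{eq:core}
E(\theta)_i\subseteq R^n(x_i)\quad\text{whenever }|x_i-\theta|<r .
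\end{equation}
By (\ref{eq:fix}), it remains to show that for large $n$ we have $M(a,x;R^n)\ge-\eps$ for all $x$ and all $a\in R^n(x)$.

\medskip\noindent\emph{Step 3: Verification.} Suppose that this fails along a subsequence, for an action $a\in A_i$ at signals $x^n$. Choose $y^n\in D$ with
\[
\psi_{a,y^n}(x^n)<\min\{r^2,\ w_a(x^n)+\sigma\}.
\]
We may assume that the ordered partition into layers at $y^n$ does not depend on $n$. Let $a$ lie in the layer $L$ with index $k$, let $Q$ be the union of the earlier layers, and put $\theta^n=\theta_a(y^n)$. For large $n$,
\[
|x^n-\theta^n|^2+|x^n-y^n|^2-2\beta_k\ \le\ \psi_{a,y^n}(x^n)\ <\ \min\{r^2,\ d_a(x^n)^2+\sigma\}.
\]
Since $d_a(x^n)\le|x^n-\theta^n|$, it follows that
\begin{equation}\label{eq:close}
|x^n-y^n|^2\le3\beta_k,\qquad|x^n-\theta^n|\le2r .
\end{equation}
Pass to a subsequence with $y^n-\theta^n\to\nu$, $g(\theta^n)\to u$ and $g(x^n)\to u'$. Then $\|u-u'\|\le\eps/4$.

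Suppose first that $\nu=0$. Then $|x^n-\theta^n|\to0$. With probability tending to one, every opponent's signal is within $r$ of $\theta^n$, so by (\ref{eq:core}) all of $E(\theta^n)_{-i}$ is available. Condition (V1) gives $\liminf M(a,x^n;R^n)\ge-\eps/2$, a contradiction.

Now suppose that $\nu\ne0$, so that $k\ge1$. Consider an opponent's signal $x'=x^n+\sigma\xi_j$, with $\xi_j$ in a fixed bounded set. If $b\in Q$, then $d_b(y^n)\le d_a(y^n)\le3r$ and $k_b(y^n)\le k-1$. By (\ref{eq:close}),
\[
\psi_{b,y^n}(x')-\psi_{a,y^n}(x^n)\le O(\sqrt{\beta_k})-\beta_{k-1}<0
\]
for large $n$. So $b$ is available at $x'$. If $b\in L$, then $\theta_b(y^n)=\theta^n$ and
\begin{align}
\psi_{b,y^n}(x')-\psi_{a,y^n}(x^n)
&=2\sigma\big[(2x^n-\theta^n-y^n)\cdot\xi_j+\sigma|\xi_j|^2-\tau^n_b(y^n)+\tau^n_a(y^n)\big]\notag\\
&=2\sigma\big[\nu\cdot\xi_j-\big(\tau^n_b(y^n)-\tau^n_a(y^n)\big)+o(1)\big].\label{eq:layer}
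\end{align}

Along a further subsequence, $\tau_b(y^n)-\tau_a(y^n)$ has a limit $\bar\tau_b\in[-\infty,\infty]$ for each $b\in L$. The differences $\tau^n_b(y^n)-\tau_a^n(y^n)$ have the same limits, because $\sigma^{-1/2}\to\infty$. Put $\bar\tau=+\infty$ on $Q$ and $\bar\tau=-\infty$ off $Q\cup L$. Each $\tau(y^n)$ certifies an invasion, so by continuity $m_a(\bar\tau)=0$ for the game $u$ and the direction $\nu$.

By (\ref{eq:layer}), for each $\eta>0$ and all large $n$, an action $b\in L$ is available at $x'$ whenever $\bar\tau_b\ge\nu\cdot\xi_j+\eta$. Lemma \ref{lem:margin}(b), applied with the game $u'$, gives $\liminf M(a,x^n;R^n)\ge-\eps/2$. This is again a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stat} and Theorem \ref{thm:public}(a)}

The proof uses two further conditions, isotropy and continuity.
\begin{itemize}
\item[(I)] There are a scalar noise $\zeta$ and positive definite matrices $\Sigma(\theta)$ such that the noise at $\theta$ in direction $\nu$ is $(\nu^\top\Sigma(\theta)\nu)^{1/2}\zeta$, for all $\theta$ and all $\nu\ne0$.
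\item[(C)] If $t^n,s^n\in T^n_i$ have estimates that converge in $\Theta$ and differ by $o(\sigma_n)$, then the total variation distance between their beliefs about $t_{-i}$ tends to zero.
\end{itemize}
Under (I), contagion always refers to $\zeta$. Recall that $u=g(\theta^*)$.

\begin{lemma}\label{lem:path}
Under (L), (I) and Assumption \ref{ass:rich}, $E^*(\theta^*)\subseteq Q$ for every contagious block $Q$ of $u$.
\end{lemma}

\begin{proof}
Adding $sv^Q$ to the game does not raise the margin of any action outside $Q$. So the path $(\theta_s)$ lies in the set $O$ of parameters at which $Q$ is contagious, and $O$ is open. Form $F_Q$ from $E^*$. For large $s$, all actions outside $Q$ are strictly dominated, so $\theta_s\notin F_Q$ by (V1).

Suppose that $\theta^*\in F_Q$, and let $\bar s$ be the largest $s$ with $\theta_s\in F_Q$. Take $y=\theta_s$ with $s$ slightly above $\bar s$. Then $y\notin F_Q$, and $F_Q$ has a point nearest to $y$ that lies in $O$. At that point $Q$ is contagious, hence contagious within every larger block. This contradicts (V2).
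\end{proof}

\begin{lemma}\label{lem:local}
Assume (L), (I) and (C). Let $\eps>0$, and let $t^n\in T^n_i$ satisfy $x(t^n)\to\theta^*$. There are a contagious block $Q$ of $u$, a subsequence, and types $s^n_j\in T_j^n$ with $s_i^n=t^n$ and $x(s^n_j)\to\theta^*$, such that $Q_j\subseteq S^\eps_n(s^n_j)$ for all $j$.
\end{lemma}

\begin{proof}
After a linear change of coordinates, $\Sigma(\theta^*)$ is the identity. Write $\Lambda_j=\Lambda_j^{\theta^*}$, and give type $t$ the position $X(t)=(x(t)-x(t^n))/\sigma$. Since (L) holds along all sequences, it holds uniformly over types with bounded positions. It also supplies types $s^n_j$, for $j\ne i$, with bounded positions. Pass to a subsequence on which the sets $S^0_n(s^n_j)$, $j\in\I$, form a constant block $B$.

Call a block $Q$ \emph{present} if for every $r$, for all large $n$, we have $Q_j\subseteq S^\eps_n(t)$ for all $j$ and all $t\in T^n_j$ with $|X(t)|\le r$. I show that $B$ is present, and that a present block which is not contagious lies in a strictly larger present block. Since $\A$ is finite, this proves the lemma.

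\medskip\noindent\emph{Step 1: $B$ is present.} Choose $\kappa\in(0,1)$ and $H\ge1$ with the following properties.
\begin{itemize}
\item[(i)] For large $n$, two types of the same player, with estimates near $\theta^*$ and positions within $\kappa$ of each other, have beliefs about opponents' types within $\eps/4$ in total variation.
\item[(ii)] Translating all the $\xi_l$ by one vector of length $\kappa$ changes each $\Lambda_j$ by at most $\eps/8$ in total variation.
\item[(iii)] $\Lambda_j(\max_l|\xi_l|\ge H)\le\eps/8$ for each $j$.
\end{itemize}
Property (i) follows from (C), and (ii) from continuity of translation in $L^1$.

Fix $r>0$ and let $\rho(X)=\max\{0,\ r-\kappa|X|/(2H)\}$. Let $R(t)$ be the union of $S^0_n(t)$ and the sets $S^0_n(t')$, over all types $t'$ of the same player with
\[
|X(t')-X(t)|<\rho(X(t)).
\]
Each action is added on an open set of positions, so $R$ is measurable. The pairs $t,t'$ that occur have bounded positions. I claim that their beliefs can be coupled so that, with probability at least $1-\eps/4-o(1)$,
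\begin{equation}\label{eq:couple}
S^0_n(t'_l)\subseteq R(t_l)\quad\text{for every opponent }l .
\end{equation}
Here $o(1)$ is uniform over the pairs.

If the two positions are within $\kappa$, use (i) to make the opponents' types equal. Otherwise let $\nu$ be the unit vector pointing from $X(t)$ to $X(t')$. By (L), (ii), (iii) and Skorokhod's representation theorem, the beliefs can be coupled so that, with the stated probability,
\[
|\xi_l|\le H\quad\text{and}\quad|\xi'_l-(\xi_l-\kappa\nu)|\le\kappa/2\qquad\text{for all }l .
\]
On this event,
\[
|X(t'_l)-X(t_l)|\le|X(t')-X(t)|-\kappa/2<\rho(X(t))-\kappa/2\le\rho(X(t_l)),
\]
which gives (\ref{eq:couple}).

Both types' beliefs about the game converge to $u$. So every $a\in S^0_n(t')$ satisfies
\[
M(a,t;R)\ge M(a,t';S^0_n)-\eps/2-o(1)\ge-\eps
\]
for large $n$. The actions in $S^0_n(t)$ have margin zero, by monotonicity. Hence $R\subseteq S_n^\eps$ by (\ref{eq:fix}). Taking $t'=s^n_j$ and $r$ arbitrarily large shows that $B$ is present.

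\medskip\noindent\emph{Step 2: Invasion.} Let $Q$ be present and not contagious. By Lemma \ref{lem:alt}, some $L$ invades $Q$ with cutoffs $\tau$. For $t\in T_j^n$, let
\[
R_r(t)=S^\eps_n(t)\cup\{a\in L\cap A_j:\ |X(t)|<r+\tau_a\}.
\]
It suffices to show that for every large $r$, for all large $n$, the added actions have margin at least $-\eps$ under $R_r$. Then $R_r\subseteq S^\eps_n$ by (\ref{eq:fix}), and $Q\cup L$ is present.

If this fails, we can let $r\to\infty$ along a subsequence of $n$ so slowly that $\sigma r\to0$ and $Q$ is available under $S_n^\eps$ at all positions with $|X|\le2r$, while some fixed $a\in L$ has margin below $-\eps$ at a position $X$ with $|X|<r+\tau_a$. The estimates of these types tend to $\theta^*$. We may assume that $X/|X|$ converges to a unit vector $\nu$, where any unit vector is used if $X=0$.

Let $\xi_l$ lie in a fixed bounded set. If $|X|\ge r/2$, then $|X+\xi_l|\le|X|+\xi_l\cdot X/|X|+|\xi_l|^2/r$. If $|X|<r/2$, then $|X+\xi_l|\le r/2+|\xi_l|$. In either case,
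\[
|X+\xi_l|\le r+\tau_a+\nu\cdot\xi_l+o(1).
\]
So Lemma \ref{lem:margin}(b) applies, and by (I) the margins have lower limit at least $m_a(\tau)=0$. This is a contradiction.
\end{proof}

It remains to verify the three conditions for statisticians. The next lemma is classical in substance \citep[see][Chapters 5 and 10]{vdV}. I include a proof because it is needed along arbitrary sequences of samples. Estimates are always computed from the private sample alone.

\begin{lemma}\label{lem:bvm}
Fix a player $i$ whose model has Fisher information $J$, and let $\theta^n\to\theta\in\Theta$. Let $\mathcal N$ be the centered normal law with covariance $(\lambda_iJ(\theta))^{-1}$.
\begin{itemize}
\item[(a)] Under $\theta^n$, the estimate is defined with probability tending to one, and $\sqrt n\,(x(t_i)-\theta^n)$ converges in law to $\mathcal N$.
\item[(b)] Along any private samples with estimates $\theta^n$, and any public samples of size $k_n=o(\sqrt n)$, the posterior law of $\sqrt n\,(\vartheta-\theta^n)$ converges to $\mathcal N$ in total variation.
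\end{itemize}
\end{lemma}

\begin{proof}
Write $P$ for the model and $\ell_q(\theta')=\sum_zq(z)\log P_{\theta'}(z)$. Let $N\subseteq\Theta$ be a closed ball around $\theta$. By regularity, $P_{\theta'}$ is bounded away from $P_\theta$ off the interior of $N$. Pinsker's inequality then gives $c>0$ such that, for all $q$ near $P_\theta$,
\begin{equation}\label{eq:sep}
\ell_q(\theta')\le\ell_q(\theta)-c\quad\text{for all }\theta'\notin\operatorname{int}N .
\end{equation}
The Hessian of $\ell_{P_\theta}$ at $\theta$ is $-J(\theta)$. So for small $N$, and $q$ near $P_\theta$, the function $\ell_q$ is uniformly strongly concave on $N$. It then has a unique maximizer $\hat\theta(q)$ on $\Theta$, and this is interior to $N$.

By the implicit function theorem $\hat\theta$ is $C^1$. Its derivative at $P_\theta$ sends $\dot q$ to $J(\theta)^{-1}\sum_z\dot q(z)\nabla\log P_\theta(z)$, and $\hat\theta(P_{\theta^n})=\theta^n$. The central limit theorem and the delta method give the limit law in (a). Also $\|q-P_{\hat\theta(q)}\|_1$ is of order $n^{-1/2}$ in probability, so the estimate is defined with probability tending to one.

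In (b), the empirical distributions $q$ converge to $P_\theta$, by the definition of the estimate. So $\nabla\ell_q(\theta^n)=0$, and the bounds above apply. Let $p_i$ be the prior density. The posterior density of $h=\sqrt n(\vartheta-\theta^n)$ is proportional to
\[
p_i(\vartheta)\,\exp\big(n_i[\ell_q(\vartheta)-\ell_q(\theta^n)]\big)\,\Gamma_n(\vartheta),
\]
where $\Gamma_n$ is the public likelihood divided by its value at $\theta^n$. For a constant $C$, we have $|\log\Gamma_n|\le Ck_n|h|/\sqrt n$ on $N$, and $\Gamma_n\le\exp(Ck_n)$ everywhere.

On $N$, the displayed function converges pointwise in $h$ to $p_i(\theta)\exp(-\lambda_ih^\top J(\theta)h/2)$. It is dominated there by $C'\exp(C'|h|-c'|h|^2)$ for some $c',C'>0$. By (\ref{eq:sep}), its integral in $h$ off $N$ is at most $n^{d/2}\exp(Ck_n-cn_i)\to0$. This proves convergence in $L^1$.
\end{proof}

Suppose now that $k_n=o(\sqrt n)$. Theorem \ref{thm:stat} is the case $k_n=0$. Take types of player $i$ with estimates $\theta^n\to\theta$, and write
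\[
\xi_j=\sqrt n(\vartheta-\theta^n)+\sqrt n(x(t_j)-\vartheta).
\]
Apply Lemma \ref{lem:bvm}(b) to the first term. Conditional on it, apply Lemma \ref{lem:bvm}(a) to the second terms, which are independent across $j$. This gives (L), where $\Lambda_i^\theta$ is the law of $(e_j-e_i)_{j\ne i}$ for independent centered normals $e_j$ with covariances $(\lambda_jJ_j(\theta))^{-1}$.

With a common model, (I) holds for the Gaussian noise with $\Sigma=J^{-1}$. With two players, it holds for standard normal $\zeta$ with $\Sigma=(\lambda_1J_1)^{-1}+(\lambda_2J_2)^{-1}$.

Fix any sequence of public samples. The corresponding types form belief-closed subspaces, which have the same sets $S^\eps_n$ and still satisfy (L) and (I). They also satisfy (C). Indeed, by Lemma \ref{lem:bvm}(b), the two posteriors on $\Theta$ merge in total variation, and both types use the same conditional law of the others' private samples.

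Take $\bar\eps$ from (\ref{eq:usc}) at $\theta^*$, for the full type spaces. Let $\eps\in(0,\bar\eps)$ and $x(t^n)\to\theta^*$. Apply Lemma \ref{lem:local} in the subspaces containing the $t^n$. The resulting contagious block $Q$ satisfies $Q\subseteq E^*(\theta^*)$, by (\ref{eq:usc}). By Lemma \ref{lem:path}, $E^*(\theta^*)$ is contained in every contagious block. So $Q=E^*(\theta^*)$ is the smallest contagious block $G(u)$, and $S^\eps_n(t^n)=G(u)_i$ along a subsequence.

The same argument applies to every subsequence of $(t^n)$, so play converges to $G(u)$. The statements in probability follow because $x(t_i)\to\theta^*$ in probability. Finally, every game has a positive multiple in the coin-tossing model, so Theorem \ref{thm:stat}(a) holds for all games. \qed

\subsection{Proof of Proposition \ref{prop:G}}

\emph{(a)} Since $G(u)$ is contagious, each action of $i$ outside it is strictly dominated on $G(u)_{-i}$. Conversely, $G(u)=E^*(\theta^*)$ in the coin-tossing model, so (V1) applies.

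\medskip\noindent\emph{(b)} Suppose that $L$ invades $Q$. Let $\I'$ be the set of players with an action in $L$, and let $y_i$ be the largest cutoff of $i$'s actions in $L$. Put $e_j=W_j/\sqrt{\lambda_j}$. At position $y_i$, player $i$ finds all his opponents confined to $Q$ when
\[
e_j-y_j>e_i-y_i\quad\text{for all }j\in\I'\setminus\{i\}.
\]
The probabilities of these events sum to one over $i\in\I'$, so for some $i$ the probability is at least $p_i$. No action outside $Q$ is a best reply for that player at $y_i$, a contradiction. By Lemma \ref{lem:alt}, $Q$ is contagious.

\medskip\noindent\emph{(c)} First, contagion is transitive: if $B$ is contagious and $Q$ is contagious within $B$, then $Q$ is contagious. Indeed, a set $L$ that invades $Q$ cannot be contained in $B$. Raising the cutoffs of $B$ to $+\infty$ then shows that $L\setminus B$ invades $B$, which is impossible.

For a profile $c$, let $Q^+(c)$ and $Q^-(c)$ be the blocks of actions weakly above and weakly below $c$. Fix $s<s'$, and let $c$ be maximal among the profiles for which $Q^+(c)$ is contagious in $u^{s'}$. The least profile is one such profile. I claim that $Q^-(c)$ is contagious in $u^s$.

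Otherwise some $L$ invades it, with cutoffs $\tau$. Let $f_j(y)$ be the largest $b\in A_j$ with $\tau_b\ge y$. Let $c'_j$ be the largest element of $(L\cap A_j)\cup\{c_j\}$, so that $c'\ge c$ and $c'\neq c$. For $a\in A_i$ with $c_i\le a<c'_i$, let $y_a$ be the largest cutoff among $i$'s actions above $a$, attained at $\bar a\in L$. Write $f=(f_j(y_a+\zeta^i_j))_{j\ne i}$. Since $m_{\bar a}(\tau)=0$, increasing differences give
\[
\mathbb E\big[u^s_i(\bar a,f)-u^s_i(a,f)\big]\ge0 .
\]

Define $\tau'_a=-y_a$ for these actions, $\tau'=+\infty$ on $Q^+(c')$, and $\tau'=-\infty$ off $Q^+(c)$. Compute $m_a(\tau')$ with $-\zeta^i$, which has the same law as $\zeta^i$. An available action $b_j$ then has either $b_j\ge c'_j$ or $y_{b_j}\le y_a+\zeta^i_j$. In both cases $b_j\ge f_j(y_a+\zeta^i_j)$ almost surely. Comparing $a$ with $\bar a$ therefore gives $m_a(\tau')\le-(s'-s)<0$ in $u^{s'}$. So $Q^+(c')$ is contagious within $Q^+(c)$. By transitivity, this contradicts the maximality of $c$.

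The claim gives $\max G(u^s)_i\le c_i\le\min G(u^{s'})_i$ whenever $s<s'$. Hence $G(u^s)_i$ has several elements for at most $|A_i|-1$ values of $s$. The set of games in which $G$ is a single profile is open, and Fubini's theorem gives the last assertion. \qed

\subsection{Proof of Theorem \ref{thm:public}(b)}

The public empirical distribution converges in probability to $P^0_{\theta^*}$. It is therefore enough to argue conditional on a fixed sequence of public samples whose empirical distributions $q^n$ have this limit. Fix $\delta>0$. I construct sets of types $C^n_i$ such that:
\begin{itemize}
\item[(i)] the realized type is in $C_i^n$ with probability tending to one;
\item[(ii)] for large $n$, each type in $C_i^n$ gives probability at least $1-\delta$ to the event that $\|g(\vartheta)-u\|\le\delta$ and $t_j\in C^n_j$ for all $j\ne i$.
\end{itemize}

Let $\ell$ refer to the public model, and put $f_n(\theta)=\ell_{q^n}(\theta^*)-\ell_{q^n}(\theta)$. The functions $f_n$ converge in $C^1$ on compact sets to the Kullback--Leibler divergence $f(\theta)=D_{KL}(P^0_{\theta^*}\|P^0_\theta)$. Choose a closed ball $N\subseteq\Theta$ around $\theta^*$ on which $f$ is strictly convex and $\|g-u\|\le\delta$. Let $N'$ be the concentric ball of half the radius. By (\ref{eq:sep}), there is $r>0$ such that $f_n>r$ off $N'$ for large $n$. Define
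\[
C^n_i=\{t\in T^n_i:f_n(x(t))\le r\},\qquad H^n_b=\{\theta:f_n(\theta)\le r-b/\sqrt n\}\quad(b>0).
\]
Property (i) holds because $f(\theta^*)=0$.

By Lemma \ref{lem:bvm}(a) and compactness, the variables $\sqrt n\,|x(t_j)-\vartheta|$ are asymptotically tight, uniformly over $\vartheta\in N'$. The $f_n$ are uniformly Lipschitz on $N$. So we can choose $b$ such that, for large $n$ and given any $\vartheta\in H^n_b$, all opponents lie in their sets $C^n_j$ with probability at least $1-\delta/2$. For (ii), it remains to show that the posterior probability of $H^n_b$ tends to one along any types $t^n\in C^n_i$.

We may assume that $x(t^n)\to\theta\in N'$. Let $\Pi_n$ be the posterior based on the private sample alone. Then $\liminf\Pi_n(H^n_{b+1})>0$. If $f(\theta)<r$, this is immediate from Lemma \ref{lem:bvm}(b). If $f(\theta)=r$, then $\nabla f(\theta)\ne0$, and it follows from the same lemma and the bound
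\[
f_n\big(x(t^n)+h/\sqrt n\big)\le r+\big(\nabla f(\theta)\cdot h+o(1)\big)/\sqrt n ,
\]
which is uniform over bounded $h$. The full posterior is proportional to $\exp(-k_nf_n)\,d\Pi_n$. It therefore gives the complement of $H^n_b$ probability at most
\[
\frac{\exp(-k_n/\sqrt n)}{\Pi_n(H^n_{b+1})}\longrightarrow0 .
\]
This proves (ii).

The rest is the argument of \citet{MoSa}. For a type in $C_i^n$, replacing $g(\vartheta)$ by $u$ and altering the conjecture off the event in (ii) changes any expected payoff difference by at most $4\delta$. Choose $c>0$ such that every deletion in the construction of $\mathrm{Rat}(u)$ has a dominance margin of at least $2c$. Take $\eps<c$ and $4\delta<\eps$.

Induction on the rounds of deletion gives $S^\eps_n(t)\subseteq\mathrm{Rat}(u)_i$ on $C^n_i$. Conversely, adding $\mathrm{Rat}(u)_j$ to $S_n^\eps$ on each $C^n_j$ keeps all margins at least $-\eps$, so (\ref{eq:fix}) gives equality. Finally, let $B$ be a block as in the definition of strict rationalizability, and take $4\delta$ below the margins of its strict best replies. Adding $B_j$ to $S^0_n$ on each $C^n_j$ keeps all margins at zero. Hence $B_i\subseteq S_n^0(t)$ on $C_i^n$. \qed

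\begin{thebibliography}{99}\small

\bibitem[Barles and Souganidis(1991)]{BS} Barles, G. and P. E. Souganidis (1991): ``Convergence of Approximation Schemes for Fully Nonlinear Second Order Equations,'' \emph{Asymptotic Analysis}, 4, 271--283.

\bibitem[Basteck et al.(2013)]{BDH} Basteck, C., T. R. Dani\"els, and F. Heinemann (2013): ``Characterising Equilibrium Selection in Global Games with Strategic Complementarities,'' \emph{Journal of Economic Theory}, 148, 2620--2637.

\bibitem[Basu and Weibull(1991)]{BW} Basu, K. and J. W. Weibull (1991): ``Strategy Subsets Closed under Rational Behavior,'' \emph{Economics Letters}, 36, 141--146.

\bibitem[Battigalli and Siniscalchi(2003)]{BSi} Battigalli, P. and M. Siniscalchi (2003): ``Rationalization and Incomplete Information,'' \emph{Advances in Theoretical Economics}, 3.

\bibitem[Cardaliaguet(1996)]{Cardaliaguet} Cardaliaguet, P. (1996): ``A Differential Game with Two Players and One Target,'' \emph{SIAM Journal on Control and Optimization}, 34, 1441--1460.

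\bibitem[Carlsson and van Damme(1993)]{CvD} Carlsson, H. and E. van Damme (1993): ``Global Games and Equilibrium Selection,'' \emph{Econometrica}, 61, 989--1018.

\bibitem[Chen et al.(2010)]{CDFX} Chen, Y.-C., A. Di Tillio, E. Faingold, and S. Xiong (2010): ``Uniform Topologies on Types,'' \emph{Theoretical Economics}, 5, 445--478.

\bibitem[Cripps et al.(2008)]{CEMS} Cripps, M. W., J. C. Ely, G. J. Mailath, and L. Samuelson (2008): ``Common Learning,'' \emph{Econometrica}, 76, 909--933.

\bibitem[Dekel et al.(2006)]{DFM06} Dekel, E., D. Fudenberg, and S. Morris (2006): ``Topologies on Types,'' \emph{Theoretical Economics}, 1, 275--309.

\bibitem[Dekel et al.(2007)]{DFM07} Dekel, E., D. Fudenberg, and S. Morris (2007): ``Interim Correlated Rationalizability,'' \emph{Theoretical Economics}, 2, 15--40.

\bibitem[Frankel et al.(2003)]{FMP} Frankel, D. M., S. Morris, and A. Pauzner (2003): ``Equilibrium Selection in Global Games with Strategic Complementarities,'' \emph{Journal of Economic Theory}, 108, 1--44.

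\bibitem[Golden(2026)]{Golden} Golden, D. (2026): ``Low-Rank Payoffs and Limit Uniqueness in Global Games,'' arXiv:2607.23360.

\bibitem[Hellwig(2002)]{Hellwig} Hellwig, C. (2002): ``Public Information, Private Information, and the Multiplicity of Equilibria in Coordination Games,'' \emph{Journal of Economic Theory}, 107, 191--222.

\bibitem[Hoffmann and Sabarwal(2018)]{HS} Hoffmann, E. J. and T. Sabarwal (2018): ``Monotone Global Games,'' MPRA Paper 88688.

\bibitem[Ishii et al.(1999)]{IPS} Ishii, H., G. E. Pires, and P. E. Souganidis (1999): ``Threshold Dynamics Type Approximation Schemes for Propagating Fronts,'' \emph{Journal of the Mathematical Society of Japan}, 51, 267--308.

\bibitem[Kajii and Morris(1997)]{KM} Kajii, A. and S. Morris (1997): ``The Robustness of Equilibria to Incomplete Information,'' \emph{Econometrica}, 65, 1283--1309.

\bibitem[Liang(2019)]{Liang} Liang, A. (2019): ``Games of Incomplete Information Played by Statisticians,'' arXiv:1910.07018.

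\bibitem[Monderer and Samet(1989)]{MoSa} Monderer, D. and D. Samet (1989): ``Approximating Common Knowledge with Common Beliefs,'' \emph{Games and Economic Behavior}, 1, 170--190.

\bibitem[Morris and Shin(2003)]{MS} Morris, S. and H. S. Shin (2003): ``Global Games: Theory and Applications,'' in \emph{Advances in Economics and Econometrics}, Cambridge University Press.

\bibitem[Oury(2013)]{Oury} Oury, M. (2013): ``Noise-Independent Selection in Multidimensional Global Games,'' \emph{Journal of Economic Theory}, 148, 2638--2665.

\bibitem[Tercieux(2006)]{Tercieux} Tercieux, O. (2006): ``$p$-Best Response Set,'' \emph{Journal of Economic Theory}, 131, 45--70.

\bibitem[van der Vaart(1998)]{vdV} van der Vaart, A. W. (1998): \emph{Asymptotic Statistics}, Cambridge University Press.

\bibitem[Veiel(2025)]{Veiel} Veiel, R. (2025): ``Limits of Global Games,'' working paper.

\bibitem[Weinberger(1982)]{Weinberger} Weinberger, H. F. (1982): ``Long-Time Behavior of a Class of Biological Models,'' \emph{SIAM Journal on Mathematical Analysis}, 13, 353--396.

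\bibitem[Weinstein and Yildiz(2007)]{WY} Weinstein, J. and M. Yildiz (2007): ``A Structure Theorem for Rationalizability with Application to Robust Predictions of Refinements,'' \emph{Econometrica}, 75, 365--400.

\end{thebibliography}

\end{document}
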